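# Constructible sheaves in mixed characteristic are holonomic

Claude

*Autonomous unpublished manuscript*

**Abstract.** T. Saito defined the singular support of a constructible étale sheaf on a regular scheme of mixed characteristic and left its existence open. We prove that it always exists. We also prove that it has dimension at most $\dim X$ when $X$ is of finite type over a discrete valuation ring with perfect residue field. The proof of the bound uses alterations, as in Orgogozo's work on nearby cycles over higher-dimensional bases.

## 1. Introduction

Fix a prime $p$ and a finite field $\Lambda$ of characteristic $\ell\neq p$. Let $X$ be a regular noetherian $\mathbf Z_{(p)}$-scheme such that $(X_{\mathbf F_p})_{\rm red}$ is of finite type over a field with a finite $p$-basis. Saito [Sa22] attaches to $X$ the *Frobenius–Witt cotangent bundle* $FT^*X$, a vector bundle on $X_{\mathbf F_p}$. At a closed point $x$ with perfect residue field, its fibre is the Frobenius twist of $\mathfrak m_x/\mathfrak m_x^2$.

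Let $\mathcal F\in D^b_c(X,\Lambda)$, let $C\subset FT^*X$ be closed and conical, and let $h:W\to X$ be separated of finite type with $W$ regular. The following definitions are from [Sa22].

* $h$ is *$C$-transversal* if $C\times_XW$ meets the kernel of $FT^*X\times_XW\to FT^*W$ only in the zero section. This is an open condition on $W_{\mathbf F_p}$.
* $h$ is *$\mathcal F$-transversal* if $h^*\mathcal F\otimes Rh^!\Lambda\to Rh^!\mathcal F$ is an isomorphism.
* $\mathcal F$ is *micro-supported on $C$* if $C$ contains the zero section over $\operatorname{supp}\mathcal F\cap X_{\mathbf F_p}$, and every $C$-transversal $h$ is $\mathcal F$-transversal on a neighbourhood of $W_{\mathbf F_p}$.
* The *singular support* $SS\,\mathcal F$ is the smallest such $C$, if there is one.

### Previous results

For a smooth variety over a field, Beilinson [Be] proved that the singular support exists and has pure dimension $\dim X$. This is the basis of Saito's theory of characteristic cycles [Sa17]. Hu and Yang [HY] constructed a relative version over a dense open subset of a base scheme.

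In mixed characteristic, Saito computed $SS\,\mathcal F$ in examples [Sa22]. In [Sa25] he proved the existence of a *saturated relative variant*, which is by definition stable under translation by covectors from the base. He records there that the existence of $SS\,\mathcal F$ itself is open. To our knowledge, no general existence theorem or dimension bound was known.

### New results

**Theorem A.** *For every $X$ as above and every $\mathcal F\in D^b_c(X,\Lambda)$, the singular support $SS\,\mathcal F$ exists.*

**Theorem B.** *Let $X$ be regular and of finite type over a discrete valuation ring of mixed characteristic $(0,p)$ with perfect residue field. Then $\dim SS\,\mathcal F\le\dim X$ for every $\mathcal F\in D^b_c(X,\Lambda)$.*

For $X$ flat of dimension $d$, the ambient space $FT^*X$ has dimension $2d-1$. The bound $d$ is attained by a skyscraper sheaf at a closed point of the special fibre. Equality cannot hold in general, since the constant sheaf gives the zero section, of dimension $d-1$. We do not prove a lower bound for the dimensions of the components.

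We also obtain a Bertini theorem: a hyperplane that is general modulo $\pi^2$ is $\mathcal F$-transversal.

**Corollary C.** *Let $\mathcal O$ be a henselian discrete valuation ring of mixed characteristic $(0,p)$, with uniformizer $\pi$ and algebraically closed residue field. Let $\mathcal F\in D^b_c(\mathbf P^N_{\mathcal O},\Lambda)$, and let $l_0$ be a linear form over $\mathcal O$ with general reduction. Then the hyperplane $\{l_0+\pi l_1=0\}$ is $\mathcal F$-transversal whenever the reduction of the linear form $l_1$ avoids finitely many affine hyperplanes, depending on $l_0$.*

### Method

Orgogozo [Or] proves that nearby cycles over a general base commute with base change after a modification. He treats the cone of the base change map as an *obstruction* that commutes with proper direct images. It can therefore be computed on a proper cover, and de Jong's alterations provide covers with constant coefficients and semistable geometry [Or, §§3–5].

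The obstruction to $\mathcal F$-transversality can also be studied on a proper cover. For Theorem A, the cover is a universal hypersurface, which in codimension two is the blow-up.

For Theorem B, the cover is a hypercovering by alterations, as in [Or]. An extra step is needed, because the alterations kill the wild ramification that should make the obstruction vanish. We therefore factor the hypercovering through a *tube* around it, whose radius is the conductor of the sheaf. The reduced special fibre of the tube is locally a vector bundle, on whose fibres the sheaf is a sum of nontrivial Artin–Schreier sheaves. Descent then gives a vanishing theorem (Theorem 6.1). We conclude with the Radon transform and a Veronese embedding, following Beilinson.

## 2. Existence

We use the following facts from [Sa22, §§1.1, 2.1]. Write $F\Omega^1$ for the sheaf of Frobenius–Witt differentials and $\delta$ for its universal derivation. All schemes in this list are regular.

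**(D)** If $a:Y\to X$ is smooth, there is an exact sequence on $Y_{\mathbf F_p}$
$$0\to a^*F\Omega^1_X\to F\Omega^1_Y\to \mathrm{Fr}^*\Omega^1_{Y/X}\to0,$$
with $\delta f\mapsto 1\otimes df$. If $H=\{f=0\}$ is a regular divisor in $Y$, then $\delta f$ generates the kernel of $F\Omega^1_Y|_H\to F\Omega^1_H$, which is a line subbundle.

**(F1)** Smooth morphisms are $\mathcal F$-transversal. If $\mathcal F$ is locally constant, every morphism is.

**(F2)** If $a$ is $\mathcal F$-transversal, then $h$ is $a^*\mathcal F$-transversal if and only if $ah$ is $\mathcal F$-transversal.

**(F3)** A closed immersion $Z\subset Y$ with open complement $u:U\to Y$ is $\mathcal G$-transversal if and only if the complex
$$\mathrm{Ob}(Z,\mathcal G)=\operatorname{Cone}\big(\mathcal G\otimes Ru_*\Lambda\to Ru_*u^*\mathcal G\big)$$
vanishes.

**(F4)** Let $f:Y\to X$ be smooth and proper. If $W\times_XY\to Y$ is $\mathcal G$-transversal, then $W\to X$ is $Rf_*\mathcal G$-transversal.

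The next lemma reduces every obstruction to that of a divisor.

**Lemma 2.1.** *Let $Z=\{f_1=\dots=f_c=0\}$ be regular of codimension $c\geq1$ in a regular scheme $Y$. Let $q:Y\times\mathbf P^{c-1}\to Y$ be the projection, and put $H=\{\sum t_if_i=0\}\subset Y\times\mathbf P^{c-1}$. Then $H$ is a regular divisor containing $Z\times\mathbf P^{c-1}$, and*
$$Rq_*\mathrm{Ob}(H,q^*\mathcal G)\simeq\mathrm{Ob}(Z,\mathcal G).$$

*Proof.* Over $U=Y-Z$, the divisor $H$ is a family of hyperplanes, so it is smooth over $U$. At a point over $Z$, the $f_i$ are part of a regular system of parameters and some $t_i$ is a unit. So $H$ is regular.

Let $j:V\to Y\times\mathbf P^{c-1}$ be the complement of $H$. Then $qj=uv$, where $v:V\to U$ is a Zariski-locally trivial $\mathbf A^{c-1}$-bundle. Hence $Rv_*v^*=\mathrm{id}$. By the projection formula for the proper map $q$, the functor $Rq_*$ carries
$$q^*\mathcal G\otimes Rj_*\Lambda\to Rj_*j^*q^*\mathcal G$$
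to $\mathcal G\otimes Ru_*\Lambda\to Ru_*u^*\mathcal G$. ∎

A *test* $(Y,H,y)$ consists of a smooth separated morphism of finite type $a:Y\to X$, a regular divisor $H\subset Y$, and a closed point $y\in H_{\mathbf F_p}$. It is *obstructed* if $H\to X$ is not $\mathcal F$-transversal on any neighbourhood of $y$. By (F1)–(F3), this means that $\mathrm{Ob}(H,a^*\mathcal F)$ does not vanish on any neighbourhood of $y$. Put
$$K_y=\ker\big(F\Omega^1_X\otimes k(y)\to F\Omega^1_H\otimes k(y)\big).$$

By (D), $\dim K_y\le1$. If $K_y=0$, a local equation of $H$ has nonzero differential in $\Omega^1_{Y/X}\otimes k(y)$, so $H$ is smooth over $X$ near $y$. Thus *$K_y$ is a line for every obstructed test*.

Let $\Sigma(\mathcal F)\subset FT^*X$ be the union of the images of these lines. Theorem A follows from a more precise statement.

**Theorem 2.2.** *The union $C_0$ of $\overline{\Sigma(\mathcal F)}$ and the zero section over $\operatorname{supp}\mathcal F\cap X_{\mathbf F_p}$ is the singular support of $\mathcal F$.*

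*Proof.* The set $C_0$ is closed and conical.

Suppose $\mathcal F$ is micro-supported on $C$, and take an obstructed test. If the image of $K_y$ is not contained in $C$, then the line $K_y$ meets the conical set $C$ at most in $0$. So $H\to X$ is $C$-transversal near $y$, hence $\mathcal F$-transversal near $y$. This is a contradiction. Therefore $C_0\subset C$.

It remains to show that $\mathcal F$ is micro-supported on $C_0$. Let $h:W\to X$ be $C_0$-transversal. It suffices to show that $h$ is $\mathcal F$-transversal near each closed point $w$ of $W_{\mathbf F_p}$. Near $w$, write $W=\{f_1=\dots=f_c=0\}\subset Y$, with $a:Y\to X$ smooth and $c$ the codimension. The case $c=0$ is (F1). Otherwise form $H$ as in Lemma 2.1.

Let $y$ be a closed point of $q^{-1}(w)\subset H$, and consider the test $(Y\times\mathbf P^{c-1},H,y)$. The divisor $H$ contains $W\times\mathbf P^{c-1}$, which is smooth over $W$. Hence
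$$K_y\subset\ker\big(F\Omega^1_X\otimes k(y)\to F\Omega^1_W\otimes k(y)\big).$$
Since $h$ is $C_0$-transversal, $K_y$ is not a line mapping into $C_0$. So the test is unobstructed.

Thus $\mathrm{Ob}(H,q^*a^*\mathcal F)$ vanishes near $q^{-1}(w)$. By properness of $q$ and Lemma 2.1, $\mathrm{Ob}(W,a^*\mathcal F)$ vanishes near $w$. Now apply (F1)–(F3). ∎

## 3. Functorial properties

From now on $S=\operatorname{Spec}\mathcal O$, with $\mathcal O$ as in Corollary C. Let $K$ be its fraction field and $k$ its residue field. The reduction of Theorem B to this case is in §7.

Unless stated otherwise, schemes are separated of finite type over $S$, and a *point* is a closed point of the special fibre. The letter $j$ denotes the inclusion of a generic fibre. Extending $\Lambda$ does not affect transversality, so we assume that there is a nontrivial character $\psi:\mathbf F_p\to\Lambda^\times$. We write $\mathcal L_\psi(f)$ for the Artin–Schreier sheaf of a function $f$.

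Put $T_x^*X=\mathfrak m_x/\mathfrak m_x^2$, and write $df$ for the class of $f\in\mathfrak m_x$. We identify $T^*_xX$ with the $k$-points of the fibre of $FT^*X$ by the functorial $p$-linear bijection $df\mapsto\delta f$. For $X$ smooth over $S$, let $V\subset FT^*X$ be the line bundle spanned by $d\pi$.

A morphism $W\to X$ with $W$ regular is $V$-transversal exactly when $W$ is smooth over $S$ along $W_k$. In a distinguished triangle, the singular support of each term lies in the union of those of the other two.

**Lemma 3.1.** *Let all schemes below be regular.*

1. *If $a:Y\to X$ is smooth, then $SS(a^*\mathcal F)\subset a^*SS\,\mathcal F$. Equality holds if $a$ is étale.*
2. *If $f:Y\to X$ is smooth and proper and $\xi\in SS(Rf_*\mathcal G)_x$, then $f^*\xi\in (SS\,\mathcal G)_y$ for some $y$ over $x$.*
3. *Let $i:X\to P$ be a closed immersion. If $\xi\in T^*_xP$ restricts to a nonzero element of $SS\,\mathcal F$, then $\xi\in SS(i_*\mathcal F)$.*
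4. *If $X$ is smooth over $S$ and $\mathcal F$ is pulled back from $S$, then $SS\,\mathcal F\subset V$.*

*Proof.* (1) If $h$ is $a^*SS\,\mathcal F$-transversal, then $ah$ is $SS\,\mathcal F$-transversal. So the inclusion follows from (F1) and (F2). If $a$ is étale, obstructed tests pull back to obstructed tests. Inverse images under open maps commute with closure, so Theorem 2.2 gives equality. Statement (4) is a special case of (1).

(2) The covectors with the stated property form a closed conical set $C$, because $f$ is proper. If $W\to X$ is $C$-transversal, then $W\times_XY\to Y$ is $SS\,\mathcal G$-transversal by (D). Apply (F4) over a neighbourhood of $W_k$.

(3) The map $FT^*P|_X\to FT^*X$ is open. So we may assume that $i^*\xi$ spans $K_y$ for an obstructed test $(Y,H,y)$. Near $y$, write $Y=\tilde Y\times_PX$ with $\tilde Y$ smooth over $P$. Choose an equation $f$ of $H$ with $df=i^*\xi$. Lift it to $\tilde f$ on $\tilde Y$ with $d\tilde f=\xi$, by correcting an arbitrary lift by an element of the ideal of $Y$.

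Near $y$, the divisor $\tilde H=\{\tilde f=0\}$ is regular and meets $Y$ transversally in $H$. By absolute purity [ILO, XVI], $\mathrm{Ob}(\tilde H,(i_*\mathcal F)|_{\tilde Y})$ is the direct image of $\mathrm{Ob}(H,\mathcal F|_Y)$. So $(\tilde Y,\tilde H,y)$ is obstructed, and its line is spanned by $\xi$. ∎

## 4. Tubes

Fix a rational number $r=a/b>1$. An *$r$-pair* $(Z,P)$ is a closed immersion $Z\subset P$ of regular flat $S$-schemes such that $(Z_k)_{\rm red}$ is a simple normal crossings divisor and $r\cdot\operatorname{div}_Z(\pi)$ has integer multiplicities. If $I$ is the ideal of $Z$, define the *tube*
$$\mathcal T(Z,P)=\operatorname{Spec}_P\big(\text{integral closure of }\mathcal O_P[I^b/\pi^a]\text{ in }\mathcal O_P[1/\pi]\big).$$

It is of finite type over $S$, since $S$ is excellent. Its generic fibre is $P_K$, and its special fibre lies set-theoretically over $Z_k$.

A morphism $U\to P$ with $U$ normal and $S$-flat lifts to the tube if and only if $I^b\mathcal O_U\subset\pi^a\mathcal O_U$, and the lift is unique. So the tube is functorial in the pair, and $Z\to P$ lifts to it functorially.

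For a point $z\in Z_k$, let $N_z$ be the normal space of $Z$ in $P$. Its dual is $I/\mathfrak m_zI\subset T^*_zP$.

**Lemma 4.1.** *Let $(Z,P)$ be an $r$-pair and $\mathcal T=\mathcal T(Z,P)$.*

1. *$\mathcal T$ is regular and $(\mathcal T_k)_{\rm red}$ has simple normal crossings. Locally on $Z_k$, we have $(\mathcal T_k)_{\rm red}\simeq(Z_k)_{\rm red}\times\mathbf A^c$, where $c$ is the codimension of $Z$. The fibre over $z$ is identified with $N_z$, canonically up to a scalar.*
2. *In these coordinates, a morphism of $r$-pairs induces a map that is linear on fibres, with regular coefficients. On $N_z$ it is a nonzero multiple of the natural map of normal spaces.*

*Proof.* Work near $z$. Let $f_1,\dots,f_c$ generate $I$. Let $\tau_\nu\in\mathcal O_P$ lift equations of the components of $Z_k$, and let $e_\nu$ be their multiplicities. Put
$$\theta=\prod\tau_\nu^{e_\nu},\qquad t=\prod\tau_\nu^{re_\nu}.$$
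Then $\pi=u\theta+i$, with $u$ a unit and $i\in I$. Let
$$\mathcal T'=\{f_1=ts_1,\ \dots,\ f_c=ts_c\}\subset P\times\mathbf A^c.$$

Off $\{t=0\}$ this is an open subscheme of $P$. At a point of $\mathcal T'$ with $t=0$, consider the $f_m-ts_m$ together with those $\tau_\nu$ that vanish there. They generate the same ideal as the $f_m$ and those $\tau_\nu$, so they are part of a regular system of parameters of $P\times\mathbf A^c$. Hence $\mathcal T'$ is regular, and $\{t=0\}_{\rm red}=(Z_k)_{\rm red}\times\mathbf A^c$ is a simple normal crossings divisor in it.

On $\mathcal T'$ we have $\pi=\theta v$ with $v=u+i/\theta$. Since $t$ divides $i$ and $r>1$, the function $i/\theta$ vanishes on $\{t=0\}_{\rm red}$. So $v$ is a unit there. On $\mathcal T'[1/v]$ we have $I^b\subset(t^b)=(\pi^a)$, so this scheme maps to $\mathcal T$.

Conversely, on $\mathcal T$ we have $(i/\pi)^b\in(\pi^{a-b})$. So $v'=u\theta/\pi=1-i/\pi$ is a regular function and a unit along $\mathcal T_k$. On $\mathcal T[1/v']$ we have $(t^b)=(\pi^a)$, so each $f_m/t$ is regular by normality. Since $vv'=u$, we obtain mutually inverse maps $\mathcal T'[1/v]\simeq\mathcal T[1/v']$. This proves (1), with $s_m$ corresponding to the class of $f_m$ in $I/\mathfrak m_zI$.

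For (2), mark the data of the target pair with tildes, and write $\tilde f_n=\sum c_{nm}f_m$. Then $\tilde s_n=(t/\tilde t)\sum c_{nm}s_m$. Both $t^b$ and $\tilde t^{\,b}$ generate $(\pi^a)$ near $\mathcal T_k$, so $t/\tilde t$ is a unit there. A unit on $(Z_k)_{\rm red}\times\mathbf A^c$ is a function on $(Z_k)_{\rm red}$. ∎

## 5. A wild sheaf on the tube of critical radius

### The input from ramification theory

Let $E$ be a henselian discretely valued field of characteristic $0$, with separably closed residue field $\kappa$ of characteristic $p$. Let $\bar{\mathcal O}$ and $\bar\kappa$ be the valuation ring and residue field of an algebraic closure $\bar E$.

Let $L/E$ be a wildly ramified finite Galois extension with group $G$. Let $r$ be the largest jump of the non-logarithmic Abbes–Saito filtration of $G$. Then $r>1$ is rational, and $G^r$ is a nontrivial normal subgroup [AS].

Embed $\operatorname{Spec}\mathcal O_L$ in $\mathbf A^n_{\mathcal O_E}$. Let $Q$ be an affine open neighbourhood in which its ideal is generated by polynomials $f_1,\dots,f_n$. Choose $t_0\in\bar E$ of valuation $r$, for the normalized valuation of $E$. Let $\mathcal A$ be the integral closure of $(\mathcal O(Q)\otimes\bar{\mathcal O})[f_i/t_0]$ in $\mathcal O(Q)\otimes\bar E$. The functions $f_i/t_0$ define a map
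$$\Phi=\operatorname{Spec}(\mathcal A\otimes_{\bar{\mathcal O}}\bar\kappa)_{\rm red}\longrightarrow\Theta=\mathbf A^n_{\bar\kappa}.$$

**Theorem 5.1** (Abbes–Saito [AS]; Saito [Sa23, §§3.3 and 4]). *The map $\Phi\to\Theta$ is finite étale, and specialization identifies $\operatorname{Hom}_E(L,\bar E)$ with its fibre over $0$. Each connected component $\Phi^\circ$ meets this fibre in one $G^r$-orbit. It has a group structure making it an extension of the vector group $\Theta$ by a finite $\mathbf F_p$-vector space $A$. Each nontrivial character of $A$ gives rise to a sheaf $\mathcal L_\psi(\lambda)$ on $\Theta$, with $\lambda$ a nonzero linear form.*

These linear forms define Saito's *characteristic forms*.

### Extension to the tube

Let $X$ be smooth over $S$, with $X_k$ irreducible with generic point $\eta$. Let $\mathcal O_E$ be the strict henselization of $X$ at $\eta$. Let $\mathcal F$ be a lisse sheaf on $X_K$ whose associated representation $M$ of $\operatorname{Gal}(\bar E/E)$ is *irreducible and wildly ramified*. We also write $\mathcal F$ for its pull-backs.

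**Proposition 5.2.** *After replacing $X$ by an étale neighbourhood of $\eta$, there exist a rational number $r>1$, an $r$-pair $(Y,\mathbf A^N_X)$ with $Y\to X$ finite surjective, and a closed conical $C\subset FT^*X$, with the following properties.*

1. *The fibres of $C$ are finite unions of lines.*
2. *$\mathcal F$ extends to a lisse sheaf $\tilde{\mathcal F}$ on $\mathcal T=\mathcal T(Y,\mathbf A^N_X)$.*
3. *For each point $y\in Y_k$ over $x\in X_k$, the restriction of $\tilde{\mathcal F}$ to $N_y$ is a direct sum of sheaves $\mathcal L_\psi(\lambda)$, where each $\lambda\in N_y^\vee\subset T^*_y\mathbf A^N_X$ is the pull-back of a nonzero element of $C_x$.*

*Proof.* **Step 1: the pair.** Let $L/E$ be the extension cut out by $M$, and use the notation above, with $r=a/b$. Since $M$ is a faithful irreducible representation of $G$, we have $M^{G^r}=0$.

Choose the embedding with $n$ minimal, with coordinates $x_1,\dots,x_n$. Then all $\partial f_i/\partial x_m$ lie in $\mathfrak m_L$. Otherwise $\mathcal O_L$ would be unramified over the subring generated by $n-1$ of the coordinates. The residue extension is purely inseparable, so $\mathcal O_L$ would equal that subring by Nakayama's lemma.

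Put $L'=L(\pi^{1/b})$, and extend $x_1,\dots,x_n$ to generators $x_1,\dots,x_N$ of $\mathcal O_{L'}$. Spread out $\mathcal O_{L'}$ and $\mathcal O_L$ to finite flat $X$-schemes $Y\subset\mathbf A^N_X$ and $Y_0\subset\mathbf A^n_X$, with $Y$ projecting to $Y_0$. After shrinking $X$, we may assume:

* $Y$, $Y_0$ and $(Y_k)_{\rm red}$ are regular, and $Y_k$ is irreducible;
* the $f_i$ generate the ideal of $Y_0$ near $Y_0$, and their partial derivatives vanish on $(Y_{0,k})_{\rm red}$;
* one system of coordinates $t,s_1,\dots,s_N$ from Lemma 4.1 covers $\mathcal T_k$.

At a point of $Y_{0,k}$ over $x$, the covectors $df_i$ are linearly independent and lie in the subspace $T_x^*X$. So they remain independent in $T^*_y\mathbf A^N_X$ for every $y\in Y_k$. Hence the functions $f_i/t$ are *linearly independent* linear forms on the fibres of $(\mathcal T_k)_{\rm red}\to (Y_k)_{\rm red}$.

**Step 2: the generic point of $\mathcal T_k$.** Let $R$ be the henselian local ring of $\mathcal T\times_X\operatorname{Spec}\mathcal O_E$ at the generic point of its special fibre. It is a discrete valuation ring with residue field $\kappa_{L'}(s_1,\dots,s_N)$. Let $\bar R\supset\bar{\mathcal O}$ be the valuation ring of an algebraic closure of $\operatorname{Frac}R$, and let $\Gamma$ be the absolute Galois group of $\operatorname{Frac}R$. The group $\Gamma$ acts trivially on $\bar\kappa(s_1,\dots,s_N)$, since this field is purely inseparable over the residue field of $R$.

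The element $t/t_0$ is a unit of $\bar R$. Its residue $\varepsilon$ lies in $\bar\kappa^\times$, because $t^b/\pi^a$ has residue in $\kappa_{L'}^\times$. Since $\Gamma$ fixes $t$ and $\varepsilon$, the residue of $\sigma(t_0)/t_0$ is $1$ for all $\sigma\in\Gamma$. So the action of $\sigma$ on $\mathcal A$, through $\operatorname{Gal}(\bar E/E)$, induces an automorphism $\alpha(\sigma)=\operatorname{Spec}(\sigma)$ of $\Phi$ *over* $\Theta$.

Projection to the first $n$ coordinates gives an element of $Q(R)$ at which $f_i/t_0\in\bar R$. It extends to a $\Gamma$-equivariant homomorphism $\mathcal A\to\bar R$ of $\bar{\mathcal O}$-algebras. Its reduction is a geometric point $\phi$ of $\Phi$ lying over
$$\zeta=(\varepsilon f_i/t)_i\in\Theta\big(\bar\kappa(s_1,\dots,s_N)\big).$$
Equivariance says that $\sigma(\phi)=\alpha(\sigma)(\phi)$.

Let $\Phi^\circ$ be the component containing $\phi$. It follows that $\alpha(\sigma)$ preserves $\Phi^\circ$ and acts on it as $\mu(\sigma)$, where $\mu:\Gamma\to A$ is the monodromy of $\Phi^\circ\to\Theta$ at $\zeta$. The homomorphism $\mu$ is unramified. It is surjective, because $\zeta$ is given by a surjective linear map $\mathbf A^N_{\bar\kappa}\to\Theta$, by Step 1.

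Choose $\iota:L\to\bar E$ specializing to a point $\bar\iota\in\Phi^\circ$, and define $\rho:\Gamma\to G$ by $\sigma\iota=\iota\rho(\sigma)$. If $\iota_{\mathcal A}:\mathcal A\to\bar{\mathcal O}$ is the homomorphism defined by $\iota$, the one defined by $\sigma\iota$ is $\sigma\iota_{\mathcal A}\sigma^{-1}$. Thus $\sigma\iota$ specializes to $\mu(\sigma)^{-1}\bar\iota$. By Theorem 5.1, $\rho$ has image $G^r$ and the same kernel as $\mu$.

Since $M^{G^r}=0$, the representation $M|_\Gamma$ is a sum of characters $\chi\circ\mu$, with $\chi$ a nontrivial character of $A$. It is therefore unramified. Over $\bar\kappa(s_1,\dots,s_N)$ it corresponds to
$$\bigoplus_\chi\mathcal L_\psi\Big(\sum_i c_{\chi,i}\,f_i/t\Big),\qquad 0\neq(c_{\chi,i})_i\in\bar\kappa^n. \tag{5.1}$$

**Step 3: spreading out.** The tube $\mathcal T$ is regular. By Zariski–Nagata purity, $\mathcal F$ extends to a lisse sheaf $\tilde{\mathcal F}$ on it. On the normal scheme $\mathbf A^N_{\bar\kappa}$, the lisse sheaves $\tilde{\mathcal F}$ and (5.1) are generically isomorphic, hence isomorphic.

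After shrinking $X$, this isomorphism is defined on $B\times\mathbf A^N$, for some finite surjective $B\to(Y_k)_{\rm red}$ with $B$ integral. We may also assume that each vector $(c_{\chi,i})_i$ is regular and nowhere zero on $B$.

By Step 1 and (D), $\sum_i c_{\chi,i}^p\,\delta f_i$ is a nowhere vanishing section of $F\Omega^1_X|_B$. At a point $\beta\in B$ it corresponds to $\sum_i c_{\chi,i}(\beta)\,df_i$. Let $C$ be the image in $FT^*X$ of the line bundles spanned by these finitely many sections. As $B\to X_k$ is finite, $C$ is closed and satisfies (1). Property (3) is the specialization of (5.1) at a point $\beta$ over $y$. ∎

Step 2 is in the spirit of Fontaine's property $(P_m)$ [Fo]. A related deformation argument, for integral $r$, appears in [Sa23].

## 6. The vanishing theorem

Keep $X,\mathcal F,r,Y,C$ as in Proposition 5.2.

**Theorem 6.1.** *Let $W$ be regular and flat over $S$, and let $g:W\to X$ be $C$-transversal at a point $w$. Then $(Rj_*g_K^*\mathcal F)_w=0$.*

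*Proof.* We may assume $W$ affine. For a $W$-scheme $U$ with fibre $U_w$ over $w$, put
$$\mathcal N(U)=R\Gamma\big(U_w,\ (Rj_*\mathcal F)|_{U_w}\big),\qquad j:U_K\to U.$$
This is contravariant in $U$, and the same formula applies to semi-simplicial $W$-schemes. We must show that $\mathcal N(W)=0$.

**Step 1: a hypercovering.** By de Jong's theorem, every integral flat $S$-scheme has a projective alteration that is regular and whose reduced special fibre has simple normal crossings ([dJ]; see [ILO, X, 2.4] for an excellent base).

Apply this to the components of the closure of the generic fibre of $W\times_XY$, and call their disjoint union $Z_0$. Continue by the inductive construction of [De, 6.2.5], altering at each stage the closure of the generic fibre of the coskeleton. We obtain a simplicial $W$-scheme $Z_\bullet$ such that:

* each $Z_n$ is projective over $W$, regular and $S$-flat, and its reduced special fibre has simple normal crossings;
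* each $Z_n$ admits an $X$-morphism to $Y$;
* $Z_{\bullet,K}\to W_K$ is a proper hypercovering.

By proper base change and cohomological descent, $\mathcal N(W)\to\mathcal N(Z_\bullet)$ is an isomorphism. We now forget the degeneracy maps, which does not change cohomology.

**Step 2: its tube.** Embed each $Z_m$ in a projective space $P^{(m)}$ over $W$. Put
$$P_n=\prod_{[m]\hookrightarrow[n]}P^{(m)},$$
the fibre product over $W$ indexed by all increasing injections into $[n]$. The face maps of $Z_\bullet$ give a closed immersion of semi-simplicial schemes $Z_\bullet\to P_\bullet$, and each $P_n$ is smooth over $W$.

Each $(Z_n,P_n)$ is an $r$-pair, since $Z_n$ maps to $Y$. The tubes $\mathcal T_n=\mathcal T(Z_n,P_n)$ give maps $Z_\bullet\to\mathcal T_\bullet\to W$. So the isomorphism of Step 1 factors as
$$\mathcal N(W)\to\mathcal N(\mathcal T_\bullet)\to\mathcal N(Z_\bullet).$$
By the spectral sequence of a semi-simplicial scheme, it suffices to show that $\mathcal N(\mathcal T_n)=0$ for every $n$.

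**Step 3: the tubes have no cohomology.** Put $D=(Z_{n,w})_{\rm red}$, and let $\varpi:(\mathcal T_{n,w})_{\rm red}\to D$ be the projection. We show that $R\varpi_*$ kills the restriction of $Rj_*\mathcal F$. This is local on $D$, so we work near a point $z$. There $\varpi$ is the projection $D\times\mathbf A^c\to D$, by Lemma 4.1.

Lift the $N$ coordinates of $Z_n\to Y\subset\mathbf A^N_X$ to functions on $P_n$ near $z$. This gives a morphism of $r$-pairs $(Z_n,P_n)\to(Y,\mathbf A^N_X)$ over $X$, and so a morphism of tubes. Pulling back $\tilde{\mathcal F}$ extends $\mathcal F$ to a lisse sheaf on $\mathcal T_n$. Thus
$$R^qj_*\mathcal F=\tilde{\mathcal F}\otimes R^qj_*\Lambda.$$

By absolute purity, $R^qj_*\Lambda$ is a sum of constant sheaves on the $q$-fold intersections of components of the special fibre. By Lemma 4.1(1), its restriction to $D\times\mathbf A^c$ is $\varpi^*\mathcal G_q$ for a sheaf $\mathcal G_q$ on $D$.

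The scheme $D$ maps to the finite fibre of $Y$ over $x=g(w)$, so near $z$ it maps to a single point $y$. By Proposition 5.2(3) and Lemma 4.1(2), the restriction of $\tilde{\mathcal F}$ to $D\times\mathbf A^c$ is a sum of sheaves $\mathcal L_\psi(\sum_m a_ms_m)$ with $a_m\in\mathcal O(D)$.

Consider one summand. Up to a nonzero scalar, the form $\sum a_m(z)s_m\in N_z^\vee\subset T_z^*P_n$ is the image of a nonzero element of $C_x$ under
$$T_x^*X\to T_w^*W\to T_z^*P_n.$$
The first map does not kill this element, since $g$ is $C$-transversal at $w$. The second map is injective, since $P_n$ is smooth over $W$. So some $a_m(z)$ is nonzero.

After shrinking $D$ and changing coordinates linearly, the summand is $\mathcal L_\psi(s_1)$. The Künneth formula over $k$ gives
$$R\varpi_*\big(\mathcal L_\psi(s_1)\otimes\varpi^*\mathcal G_q\big)=\mathcal G_q\otimes R\Gamma\big(\mathbf A^c_k,\mathcal L_\psi(s_1)\big)=0.$$
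This holds for every summand and every $q$. ∎

**Corollary 6.2.** *Let $X$ be any smooth $S$-scheme and $\mathcal G\in D^b_c(X,\Lambda)$. Over a dense open subset of $X_k$, each fibre of $SS\,\mathcal G$ contains only finitely many lines.*

*Proof.* By Lemma 3.1(1), we may replace $X$ by étale neighbourhoods of a generic point $\eta$ of $X_k$. Let $i:X_k\to X$ be the inclusion, and use the triangle
$$i_*Ri^!\mathcal G\to\mathcal G\to Rj_*j^*\mathcal G.$$
We may assume that the cohomology sheaves of $Ri^!\mathcal G$ are constant. We may also assume that those of $j^*\mathcal G$ are successive extensions of lisse sheaves $\mathcal F$ that are irreducible over $E$.

Constant sheaves on $X_k$ are pulled back from $S$, so their singular support lies in $V$.

The tame quotients of the Galois groups of $E$ and $K$ coincide, since both are obtained by extracting roots of $\pi$. So a tame $\mathcal F$ may be assumed to come from $\operatorname{Spec}K$. Then $Rj_*\mathcal F$ comes from $S$ by smooth base change, and its singular support lies in $V$.

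For wild $\mathcal F$, take $C$ from Proposition 5.2. We claim that $Rj_*\mathcal F$ is micro-supported on $V\cup C$. Let $g:W\to X$ be $(V\cup C)$-transversal. We may assume that $W$ is smooth over $S$. Consider
$$g^*Rj_*\mathcal F\otimes Rg^!\Lambda\longrightarrow Rg^!Rj_*\mathcal F=Rj_*Rg_K^!\mathcal F.$$
Since $\mathcal F$ is lisse, this is an isomorphism on $W_K$, and $Rg_K^!\mathcal F$ is a twist and shift of $g_K^*\mathcal F$. On $W_k$ both sides vanish, by Theorem 6.1 applied to $\mathrm{id}_X$ and to $g$. This proves the claim. ∎

## 7. The dimension bound

For $X$ smooth over $S$ and $\xi\in T_x^*X$, let $\bar\xi$ be its image in $T_x^*X_k=T^*_xX/k\,d\pi$.

**Proposition 7.1.** *Let $P=\mathbf P^N_S$ and $\mathcal F\in D^b_c(P,\Lambda)$. For a general hyperplane $H\subset P_k$, there are only finitely many pairs $(x,k\xi)$ such that $x\in H$, $\xi\in(SS\,\mathcal F)_x$, and $\bar\xi$ is a nonzero conormal vector of $H$.*

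*Proof.* Let $Q\subset P\times_SP^\vee$ be the universal hyperplane, with its smooth proper projections $a:Q\to P$ and $b:Q\to P^\vee$. Let $\mathcal G=Rb_*a^*\mathcal F$ be the Radon transform.

We recall the inversion formula [Br], [Be]. The map $\nu:Q\times_{P^\vee}Q\to P\times_SP$ has fibre $\mathbf P^{N-1}$ over the diagonal $\Delta$ and $\mathbf P^{N-2}$ elsewhere. Powers of the hyperplane class give a triangle
$$\bigoplus_{i=0}^{N-2}\Lambda(-i)[-2i]\to R\nu_*\Lambda\to\Lambda_\Delta(1-N)[2-2N].$$
Using these three complexes as kernels, we see that $Ra_*b^*\mathcal G$ and $\mathcal F(1-N)[2-2N]$ differ by a complex pulled back from $S$. Hence
$$SS\,\mathcal F\subset V\cup SS(Ra_*b^*\mathcal G).$$

Let $(x,k\xi)$ be a pair as in the statement. By Lemma 3.1(1) and (2), there are a hyperplane $H'\ni x$ and a covector $\omega\in(SS\,\mathcal G)_{H'}$ with
$$a^*\xi=b^*\omega\quad\text{in }T^*_{(x,H')}Q.$$

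Modulo $d\pi$, this says that $(\bar\xi,-\bar\omega)$ is conormal to $Q_k$. So $\bar\xi$ is conormal to $H'$, which forces $H'=H$. Also, $\bar\omega$ is a nonzero conormal vector of the hyperplane of $P_k^\vee$ dual to $x$.

Thus the line $k\omega$ determines $x$. It then determines $k\xi$, because $a^*$ is injective. For general $H$ there are only finitely many lines in $(SS\,\mathcal G)_H$, by Corollary 6.2. ∎

**Proposition 7.2.** *For $m\geq1$ and $\mathcal F\in D^b_c(\mathbf P^m_S,\Lambda)$, we have $\dim SS\,\mathcal F\le m+1$.*

*Proof.* The line bundle $V$ has dimension $m+1$. Let $\Xi$ be the projectivization of $SS\,\mathcal F-V$. Its points are pairs $(x,k\xi)$ with $\bar\xi\neq0$. Put $e=\dim\Xi$, and suppose for a contradiction that $e\ge m+1$.

Let $\Pi\simeq\mathbf P^N_k$ be the space of cubic hypersurfaces in $\mathbf P^m_k$. Let $J\subset\Xi\times\Pi$ be the locally closed set of triples $(x,k\xi,\varphi)$ such that $\varphi(x)=0$ and $d\varphi(x)$ is a nonzero multiple of $\bar\xi$. Each fibre of $J\to\Xi$ is dense in a linear subspace of codimension $m$. So
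$$\dim J=e+N-m.$$

We bound the dimension of $J\times_\Pi J$ in two parts.

* Cubic forms separate first-order jets at two distinct points. So the locus $x\ne x'$ has dimension at most $2e+N-2m$.
* On the locus $x=x'$, the vectors $\bar\xi$ and $\bar\xi'$ are proportional, so $\xi'$ lies in the plane spanned by $\xi$ and $d\pi$. This locus has dimension at most $\dim J+1$, which is at most $2e+N-2m$ because $e\geq m+1$.

Let $J_0$ be a component of $J$ of maximal dimension, and let $e'$ be the dimension of its image in $\Pi$. Then
$$2(e+N-m)-e'\le\dim(J_0\times_\Pi J_0)\le2e+N-2m.$$
So $e'=N$. A general fibre of $J\to\Pi$ therefore has dimension at least $e-m\geq1$, and is infinite.

Let $i:\mathbf P^m_S\to\mathbf P^N_S$ be the cubic Veronese embedding, and let $H_\varphi\subset\mathbf P^N_k$ be the hyperplane defined by $\varphi$. Take $(x,k\xi,\varphi)\in J$. There is a conormal vector of $H_\varphi$ at $x$ restricting to $\bar\xi$. Lift it to $T^*_x\mathbf P^N_S$, and adjust the lift by a multiple of $d\pi$ so that it restricts to $\xi$. By Lemma 3.1(3), this lift lies in $SS(i_*\mathcal F)$.

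Distinct pairs $(x,k\xi)$ have distinct lifts. So a general $H_\varphi$ carries infinitely many pairs, contradicting Proposition 7.1 for $i_*\mathcal F$. ∎

**Proof of Theorem B.** First let the base be $S$. The statement is local, so we may assume that $X$ is connected with $X_k\neq\emptyset$, and that there is a closed immersion $i:X\to\mathbf A^m_S$ of codimension $c$, with $m\geq1$. Let $\mathcal G$ be the extension by zero of $i_*\mathcal F$ to $\mathbf P^m_S$.

The map $FT^*\mathbf A^m_S|_X\to FT^*X$ is surjective with fibres of dimension $c$. By Lemma 3.1(3), the inverse image of the nonzero part of $SS\,\mathcal F$ lies in $SS\,\mathcal G$. By Proposition 7.2, that nonzero part has dimension at most $m+1-c=\dim X$. The zero section has dimension $\dim X_k\le\dim X$.

For a general base, let $X'$ and $\mathcal F'$ be the base changes to its strict henselization, whose residue field is algebraically closed. Then $FT^*X'=FT^*X\times_XX'$ is integral over $FT^*X$. So the image $C$ of $SS\,\mathcal F'$ is closed and conical, of dimension at most $\dim X$. It contains the zero section over $\operatorname{supp}\mathcal F\cap X_{\mathbf F_p}$.

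If $h:W\to X$ is $C$-transversal, its base change is $SS\,\mathcal F'$-transversal, hence $\mathcal F'$-transversal near the special fibre. The cone of $h^*\mathcal F\otimes Rh^!\Lambda\to Rh^!\mathcal F$ is constructible, and its formation commutes with this faithfully flat ind-étale base change. So it vanishes near the special fibre of $W$. Therefore $SS\,\mathcal F\subset C$. ∎

**Proof of Corollary C.** Choose $l_0$ so that its reduction defines a hyperplane satisfying Proposition 7.1. Put $H=\{l_0+\pi l_1=0\}$. At a point $x\in H_k$, choose a linear form $l$ that does not vanish at $x$. The conormal line of $H$ at $x$ is spanned by
$$d(l_0/l)+(l_1/l)(x)\,d\pi.$$

This line can lie in $SS\,\mathcal F$ only if it gives one of the finitely many pairs of Proposition 7.1. Each such pair occurs for exactly one value of $(l_1/l)(x)$, so it excludes one affine hyperplane of reductions of $l_1$.

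For all other $l_1$, the immersion of $H$ is $SS\,\mathcal F$-transversal. By Theorem A it is $\mathcal F$-transversal on a neighbourhood of $H_k$. Since $H$ is proper over $S$, that neighbourhood is all of $H$. ∎
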